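\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\h}{\tfrac12}
\newcommand{\ih}{\tfrac i2}
\newcommand{\R}{\mathbb R}
\newcommand{\bt}{\mathbf t}
\newcommand{\sT}{\mathsf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Logarithmic corrections via TT-relations]{Logarithmic corrections in Heisenberg spin chains\\ via TT-relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The antiferromagnetic Heisenberg chain and its integrable spin-$\frac k2$ versions are expected to approach their conformal limit only logarithmically. We prove the leading logarithmic corrections for all spins. For a ring of even length $N$, the correction to the central charge $\frac{3k}{k+2}$ is $\frac{3k^2}{8\ln^3N}$, as predicted by Affleck, Gepner, Schulz and Ziman. The same term appears in the free energy, with $N$ replaced by the inverse temperature $\beta$. For the open chain the correction is $-\frac{9k}{2\ln^2N}$. The zero-field susceptibility behaves as $\frac k{\pi^2}\bigl(1+\frac k{2\ln\beta}\bigr)$, which for $k=1$ is the formula of Eggert, Affleck and Takahashi. No string hypothesis or analyticity assumption is made. The proof uses the whole hierarchy of TT-relations of closed and open chains. At large auxiliary spin this hierarchy behaves as an elliptic equation in a half-plane, and all four corrections are amplitudes of a single mode of that equation.
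\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background \& motivations}
Let $V_j$ be the irreducible $sl_2$-module of spin $j/2$, and fix $k\geq1$. On $V_k\otimes V_k$, with $P_\ell$ the projector on total spin $\ell$, set
\[
\mathsf h=\sum_{\ell=0}^kH_\ell P_\ell\ ,\qquad H_\ell=\sum_{m=1}^{\ell}\frac1m\ .
\]
We study the Hamiltonians
\begin{equation}\label{ham}
\cH^{\rm open}=\sum_{n=1}^{N-1}\mathsf h_{n,n+1}\ ,\qquad \cH^{\rm ring}=\cH^{\rm open}+\mathsf h_{N,1}
\end{equation}
on $V_k^{\otimes N}$. For $k=1$ we have $\mathsf h=\vec S_1\cdot\vec S_2+\frac34$, the Heisenberg antiferromagnet. For $k\geq2$ these are the chains of Takhtajan and Babujian \cite{Ta,Ba}.

At low energy they are expected to be described by the level $k$ Wess--Zumino--Witten model, perturbed by a marginally irrelevant interaction. The coupling of this interaction decays only as the inverse logarithm of the length scale. Building on \cite{Ca}, Affleck, Gepner, Schulz and Ziman \cite{AGSZ} predicted from it a correction of order $\ln^{-3}N$ to the central charge. Eggert, Affleck and Takahashi \cite{EAT} predicted that the susceptibility of the spin-$\h$ chain reaches zero temperature with infinite slope. Affleck and Qin \cite{AQ} treated the open spin-$\h$ chain, and Lukyanov \cite{Lu} obtained higher orders. All these works assume the field-theoretic description.

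Deriving the logarithms from the lattice Hamiltonian has proved delicate. For $k=1$, the Bethe ansatz calculation of Woynarovich and Eckle \cite{WE} gave the coefficient $0.3433$ where field theory gives $3/8$. Kl\"umper's analysis of nonlinear integral equations \cite{Kl} supports the field-theoretic values. These equations, like their higher spin versions \cite{Su}, rest on assumptions about the zeros of transfer matrix eigenvalues.

On the rigorous side, for $k=1$ one has the bulk energy \cite{YY,DKKMT}, the $1/N$ spectrum in a non-zero magnetic field \cite{Ko}, and the free energy at high temperature \cite{GGKS}. We know of no proof of any of the logarithmic terms above, even for $k=1$.

\subsection{Goal \& approach}
Our goal is to prove these terms for all $k$. For the open chain we use a special case of the relations of Baseilhac, Gainutdinov and Lemarthe \cite{BGL}. They treat the fusion hierarchy of open chains, the TT-relations, as one family of identities valid for all spins and inhomogeneities, in which the chain enters only through a quantum determinant. They also propose to extract information from the limit of infinite auxiliary spin, a limit that appears here in a different role. We proceed in three steps.
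\begin{itemize}
\item[(i)] We move the inhomogeneities to a point where a product of singlets is an eigenvector. Along the way the T-system prevents zeros from entering the physical strip. This gives exact integral equations for the ground state energies and the free energy.
\item[(ii)] We regard the fusion level $j$ as a second coordinate, next to the spectral parameter. The T-system is a discrete Liouville equation \cite{KLWZ}, and in integral form it obeys a maximum principle. The central charge is produced near one point of the boundary of the half-plane, the \emph{kink}. Distant features of the solution act on the kink through a mode that grows like $\sigma j^2$.
\item[(iii)] We show that this mode shifts the central charge by $36k\sigma/\pi^2$, and we compute $\sigma$ in each case with explicit barriers.
\end{itemize}

Several ingredients are classical. The passage from a T-system to integral equations, \emph{assuming} a zero-free strip, and the dilogarithm evaluation of the central charge go back to \cite{KR,KP}; see the review \cite{KNS}. Continuation of a ground state in a parameter appears in \cite{YY}, and uniqueness for finite Y-systems is proved in \cite{HR}. The quantum transfer matrix is used as in \cite{Kl,Su}. Testing a monotone scheme against smooth barriers is standard in numerical analysis \cite{BS}. The main new ingredient is the analysis in steps (ii) and (iii).

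\subsection{Main results}
Put $\eta(z)=\sum_{n\geq0}(-1)^n/(z+n)$ and
\begin{equation}\label{const}
c_k=\frac{3k}{k+2}\ ,\qquad e_k=\frac{H_k+\eta(k+1)-\ln2}2\ ,\qquad e_k^{\rm s}=\frac\pi4-H_k-\frac12\,\eta\Bigl(\frac{k+1}2\Bigr)\ .
\end{equation}
For instance, $e_1=1-\ln2$ and $e_2=\h$.

\begin{thm}\label{thmE}
As $N\to\infty$ through even values, the lowest eigenvalues of \eqref{ham} satisfy
\begin{align}
E_0^{\rm ring}&=Ne_k-\frac{\pi^2}{12N}\Bigl(c_k+\frac{3k^2}{8\ln^3N}+o(\ln^{-3}N)\Bigr)\ ,\label{Ering}\\
E_0^{\rm open}&=Ne_k+e_k^{\rm s}-\frac{\pi^2}{48N}\Bigl(c_k-\frac{9k}{2\ln^2N}+o(\ln^{-2}N)\Bigr)\ .\label{Eopen}
\end{align}
\end{thm}

Let $S^z$ be the total spin along the $z$-axis, and let
\[
f(\beta,B)=-\lim_{N\to\infty}\frac1{\beta N}\ln\Tr e^{-\beta(\cH^{\rm ring}-BS^z)}
\]
be the free energy per site. It is even in $B$, and analytic in $B$ by \cite{Ar}. The zero-field susceptibility is $\chi(\beta)=-\partial_B^2f(\beta,0)$.

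\begin{thm}\label{thmT}
As $\beta\to\infty$,
\begin{align}
f(\beta,0)&=e_k-\frac1{3\beta^2}\Bigl(c_k+\frac{3k^2}{8\ln^3\beta}+o(\ln^{-3}\beta)\Bigr)\ ,\label{free}\\
\chi(\beta)&=\frac k{\pi^2}\Bigl(1+\frac k{2\ln\beta}+o(\ln^{-1}\beta)\Bigr)\ .\label{susc}
\end{align}
\end{thm}

The terms without logarithms are the familiar ones. Equation \eqref{Ering} is the prediction of \cite{AGSZ}, and \eqref{susc} at $k=1$ is that of \cite{EAT}. Equation \eqref{Eopen} gives, for every spin, the open-chain correction to the ground state energy in the setting of \cite{AQ}. We do not prove the higher order terms of \cite{Lu}.

Section~\ref{sec2} sets up the TT-relations and their large spin limit. Section~\ref{sec3} carries out step (i). Section~\ref{sec4} determines the response of the kink, and Section~\ref{sec5} proves the two theorems. Section~\ref{sec6} lists some open questions. The TT-relations are proved in Appendix~\ref{appA}, so that nothing depends on the conjecture assumed in \cite{BGL}.

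\medskip
\noindent{\bf Conventions.} The length $N\geq2$ is even. We write $g^\pm(x)=g(x\pm\ih)$, and $[n]_h=\sinh(nh)/\sinh h$ with $[n]_0=n$. We set
\[
\Sigma=\{|\operatorname{Im}x|\leq\h\}\ ,\qquad s(x)=\frac1{2\cosh\pi x}\ ,
\]
so that $\int_\R s=\h$ and $|s'|\leq\pi s$. The symbol $*$ denotes convolution on $\R$. Estimates are uniform in the spectral parameter and in $j$, in the stated ranges.

\section{Fused transfer matrices and TT-relations}\label{sec2}
This section collects the algebraic input. We recall fusion, derive a normalized T-system, and describe the transfer matrices at large auxiliary spin.

\subsection{Fused R-matrices}
Let $I_j=\{\frac{|j-k|}2+1,\frac{|j-k|}2+2,\dots,\frac{j+k}2\}$, a set with $\min(j,k)$ elements. On $V_j\otimes V_k$ define
\[
R_j(u)=\sum_\ell\ \prod_{m\in I_j,\,m\leq\ell}(u+m)\prod_{m\in I_j,\,m>\ell}(u-m)\ P_\ell\ ,\qquad L_j(x)=i^{-\min(j,k)}R_j(ix-\h)\ .
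\]
In particular $L_1(x)=x-i\vec\sigma\cdot\vec S$, and with $\mathcal P$ the permutation,
\begin{equation}\label{reg}
R_k(u)=k!\,\mathcal P\bigl(1+u(2\mathsf h-H_k)+O(u^2)\bigr)\ .
\end{equation}
Let $g_j(x)=\prod_{m\in I_j}(x^2+m^2)$. Let $\phi_j=1$ for $j\leq k$, and $\phi_j(x)=\prod_r(x+ir)$ for $j>k$, where $r$ runs from $-\frac{j-k-1}2$ to $\frac{j-k-1}2$ in unit steps. Put $\hat L_j=\phi_jL_j$.

The R-matrices satisfy the Yang--Baxter equation for all triples of spins, and they have the following fusion properties \cite{KRS,KR}.
\begin{itemize}
\item[(F1)] $\hat L_j(x)$ is the restriction to $V_j\subset V_1^{\otimes j}$ of an ordered product of the operators $L_1(x+ir)$, $r=-\frac{j-1}2,\dots,\frac{j-1}2$. The same holds with the roles of $V_j$ and $V_k$ exchanged.
\item[(F2)] For $x=y+\frac{i(j+1)}2$, the product $L_1(x)\hat L_j(y)$ is block triangular for the decomposition $V_1\otimes V_j=V_{j+1}\oplus V_{j-1}$, with the same shape for all $y$. Its diagonal blocks are $\hat L_{j+1}(y+\ih)$ and $g_1(x-\ih)\hat L_{j-1}(y-\ih)$.
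\end{itemize}

\subsection{TT-relations and normalized T-system}
Let $\nu=0$ for the ring and $\nu=1$ for the open chain. Take inhomogeneities $\theta_n=(-1)^ni\epsilon$ with $0\leq\epsilon\leq\h$, and a twist $h\geq0$, with $h=0$ if $\nu=1$. Write $\vec S_0$ for the spin operators of the auxiliary space $V_j$, and set
\begin{gather*}
M_j(x)=L_{j,N}(x-\theta_N)\cdots L_{j,1}(x-\theta_1)\ ,\qquad \bar M_j(x)=L_{j,1}(x+\theta_1)\cdots L_{j,N}(x+\theta_N)\ ,\\
\bt_j(x)=\tr_{V_j}\bigl(e^{2hS_0^z}M_j(x)\bar M_j(x)^\nu\bigr)\ ,\qquad \bt_0=1\ .
\end{gather*}
This is a polynomial in $x$ with leading coefficient $[j+1]_h$. For a scalar function $g$ we abbreviate
\[
\langle g\rangle(x)=\bigl(g(x+i\epsilon)\,g(x-i\epsilon)\bigr)^{(1+\nu)N/2}\ .
\]

\begin{prop}\label{propTT}
The operators $\sT_j(x)=x^\nu\langle\phi_j\rangle(x)\,\bt_j(x)$ commute with each other. For $x=y+\frac{i(j+1)}2$ they satisfy
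\begin{equation}\label{TT}
\sT_1(x)\sT_j(y)=(x-\ih)^\nu\,\sT_{j+1}(y+\ih)+(x+\ih)^\nu\,\langle g_1\rangle(x-\ih)\,\sT_{j-1}(y-\ih)\ .
\end{equation}
Consequently,
\begin{equation}\label{Traw}
(x^2+\tfrac14)^\nu\,\bt_j^+\bt_j^-=\bigl(x^2+\tfrac{(j+1)^2}4\bigr)^\nu\langle g_j\rangle+x^{2\nu}\langle x\rangle^{\delta_{jk}}\,\bt_{j+1}\bt_{j-1}\ .
\end{equation}
\end{prop}

For $\nu=1$, \eqref{TT} is the rational, free-boundary form of the TT-relations of \cite{BGL}; see also \cite{MN}. The proof is in Appendix~\ref{appA}.

To remove the scalar factors, put
\[
G(z)=\sqrt2\,\frac{\Gamma(\frac z2+\frac34)}{\Gamma(\frac z2+\frac14)}\ ,\qquad \gamma_m(x)=G(m+ix)G(m-ix)\ ,\qquad \kappa_j=\prod_{m\in I_j}\gamma_m\ .
\]
The function $\gamma_m$ is even, positive on $\R$, and holomorphic without zeros for $|\operatorname{Im}x|<m+\h$. Stirling's formula gives
\begin{equation}\label{stirling}
\gamma_m(x)=(x^2+m^2)^{1/2}\bigl(1+O(1/(|x|+m))\bigr)
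\end{equation}
for $|\operatorname{Im}x|\leq1$ and $|x|+m$ large. From $G(z+\h)G(z-\h)=z$ and the reflection formula,
\[
\gamma_m^+\gamma_m^-=\gamma_{m+1/2}\,\gamma_{m-1/2}=x^2+m^2\ ,\qquad \gamma_{1/2}(x)=x\coth\tfrac{\pi x}2\ .
\]
Hence $\kappa_j^+\kappa_j^-=g_j$ and $\kappa_{j+1}\kappa_{j-1}=g_j\,\gamma_{1/2}^{-\delta_{jk}}$. The normalized transfer matrices
\[
\tau_j=\frac{\bt_j}{\langle\kappa_j\rangle}\Bigl(\frac{\gamma_{1/2}}{\gamma_{(j+1)/2}}\Bigr)^\nu
\]
are holomorphic and bounded on $\Sigma$, and they tend to $[j+1]_h$ at both ends of it. Equation \eqref{Traw} becomes
\begin{equation}\label{Tsys}
\tau_j^+\tau_j^-=1+w_j\,\tau_{j+1}\tau_{j-1}\ ,\qquad \tau_0=1\ ,
\end{equation}
where
\begin{equation}\label{source}
w_j(x)=\tanh^{2\nu}\frac{\pi x}2\ \Bigl(\frac{\cosh\pi x-\cos\pi\epsilon}{\cosh\pi x+\cos\pi\epsilon}\Bigr)^{\delta_{jk}(1+\nu)N/2}\ .
\end{equation}
Note that $0\leq w_j\leq1$ on $\R$. We use the same letters for the operators and for their joint eigenvalues.

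\subsection{Large auxiliary spin}
Let $\mathcal S\subset V_k^{\otimes N}$ be the space of singlets if $h=0$, and the zero weight space if $h>0$. It is invariant under all $\bt_j(x)$. Let
\[
\tau_j^\emptyset=[j+1]_h\bigl(\gamma_{1/2}/\gamma_{(j+1)/2}\bigr)^\nu
\]
be the value of $\tau_j$ for the empty chain.

\begin{lem}\label{lemlarge}
Fix $N$ and $h$. Uniformly in $\epsilon$ and $x\in\Sigma$, we have $\|\tau_j(x)\|=O([j+1]_h)$. Moreover, the restriction of $\tau_j/\tau_j^\emptyset$ to $\mathcal S$ tends to the identity as $j\to\infty$.
\end{lem}

\begin{proof}
Let $j\geq k$ and $d=(1+\nu)kN$. By (F1), the entries of $M_j\bar M_j^\nu$ in the quantum space are polynomials of degree at most $d$ in $x$ and $\vec S_0$, with coefficients independent of $j$. Since $\|S_0^\alpha\|\leq j/2$, the first claim follows from \eqref{stirling}.

Treating the $S_0^\alpha$ as commuting variables, the top degree part is the action of the $2\times2$ matrix $(x-i\vec\sigma\cdot\vec S_0)^{1+\nu}$ on $V_k^{\otimes N}$. On singlets a matrix acts by the power $kN/2$ of its determinant. So for $h=0$ the compression of $M_j\bar M_j^\nu$ to $\mathcal S$ equals $(x^2+\vec S_0^{\,2})^{d/2}$, up to terms of lower degree.

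For $h>0$, the auxiliary vector with $S_0^z=\frac j2-r$ enters the trace with relative weight $O(e^{-2hr})$. In this vector, replacing $S_0^z$ by $j/2$ and $S_0^\pm$ by $0$ changes the expectation of a monomial of degree $n$ by $O((r+1)j^{n-1})$. After this replacement the matrix is $\operatorname{diag}(x-\frac{ij}2,x+\frac{ij}2)$, and it acts on the zero weight space by the power $kN/2$ of its determinant.

In both cases, $\bt_j|_{\mathcal S}=[j+1]_h\,(x^2+j^2/4)^{d/2}(1+O(1/j))$. We conclude by \eqref{stirling}.
\end{proof}

\section{From the T-system to integral equations}\label{sec3}
Here we show that one eigenvalue has no zeros in $\Sigma$ and dominates all the others. We then express the energies and the free energy through it.

\subsection{A comparison principle}
A \emph{source} is a sequence $w=(w_j)_{j\geq1}$ of measurable functions $\R\to[0,1]$. It is \emph{simple} if $w_j=1$ for all $j\neq k$. Consider the system
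\begin{equation}\label{TBA}
u_j=s*\ell_j\ ,\qquad \ell_j=\ln(1+Y_j)\ ,\qquad Y_j=w_j\,e^{u_{j+1}+u_{j-1}}\ ,\qquad u_0=0\ .
\end{equation}
A subsolution satisfies $u_j\leq s*\ell_j$ instead. We will often use the following fact:
\begin{equation}\label{convex}
D_j\geq0,\quad D_0=0,\quad 2D_j\leq D_{j+1}+D_{j-1},\quad D_j=o(j)\qquad\Longrightarrow\qquad D_j=0\ \text{ for all }j\ .
\end{equation}

\begin{lem}\label{lemcomp}
Suppose that $h=0$, or that $h>0$ and $w$ is simple.
\begin{enumerate}
\item There is a unique solution $u=u[w,h]$ of \eqref{TBA} with each $u_j$ bounded and $u_j=jh+o(j)$ uniformly on $\R$. It is non-decreasing in $w$, and $0\leq u_j\leq\ln[j+1]_h$. If $w$ is simple, then
\begin{equation}\label{apriori}
[j-k+1]_h\leq e^{u_j}\leq[j+1]_h\qquad(j\geq k)\ .
\end{equation}
\item If $u'$ is a subsolution with each $u'_j$ bounded above and $\sup u'_j\leq jh+o(j)$, then $u'\leq u$.
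\item If a sequence of such sources converges pointwise, the solutions converge locally uniformly to the solution for the limit.
\end{enumerate}
\end{lem}

\begin{proof}
The function $p\mapsto\ln(1+w_je^p)$ is non-decreasing and $1$-Lipschitz. So $D_j=\sup(u_j'-u_j)_+$ satisfies the hypotheses of \eqref{convex}. This gives (2), uniqueness and monotonicity.

Since $[j+1]_h^2=1+[j+2]_h[j]_h$, the constants $\ln[j+1]_h$ form a supersolution. Zero is a subsolution, and for simple $w$ so is $\ln[(j-k)_++1]_h$. The iterates of the supersolution decrease to a solution lying between these bounds.

Finally, $|s'|\leq\pi s$ makes the solutions equicontinuous for each $j$. Then (3) follows from the Arzel\`a--Ascoli theorem, dominated convergence and uniqueness.
\end{proof}

We write $u[w]=u[w,0]$.

\subsection{The positive eigenvalue}
\begin{thm}\label{thmpos}
Let $w$ be given by \eqref{source}. For each $\epsilon\in[0,\h]$ there is a joint eigenvalue such that no $\tau_j$ vanishes on $\Sigma$, and $\tau_j=e^{u_j[w,h]}$ on $\R$. Every joint eigenvalue satisfies $|\tau_j|\leq e^{u_j[w,h]}$ on $\R$.
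\end{thm}

\begin{proof}
A bounded harmonic function $g$ on $\Sigma$, continuous up to the boundary, satisfies $g=s*(g^++g^-)$ on $\R$. A subharmonic function bounded above satisfies the corresponding inequality. By \eqref{Tsys}, $\ln|\tau_j|$ is therefore a subsolution of \eqref{TBA} for every joint eigenvalue. The last claim now follows from Lemmas~\ref{lemlarge} and~\ref{lemcomp}.

Call a joint eigenvalue on $\mathcal S$ \emph{positive} if every $\tau_j$ is positive on $\R$ and has no zeros on $\Sigma$. Then $\ln\tau_j$ solves \eqref{TBA}, and it equals $u_j[w,h]$ by Lemma~\ref{lemlarge}. We show that the set of $\epsilon$ admitting a positive eigenvalue is non-empty, closed and open.

\emph{It contains $\epsilon=\h$.} On the singlet $\Omega$ of two sites, $\vec S_1\Omega=-\vec S_2\Omega$. Using $(\vec\sigma\cdot\vec S)^2=\frac{k(k+2)}4-\vec\sigma\cdot\vec S$, we get
\[
L_{1,2}(x-\ih)L_{1,1}(x+\ih)\,\Omega=g_1(x)\,\Omega\ ,
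\]
and likewise with the two sites exchanged. So $M_1$ and $\bar M_1$ act on $\Omega^{\otimes N/2}$ as the scalar $g_1^{N/2}$. By (F1) and \eqref{phi} below, this vector has eigenvalue $\bt_j=[j+1]_h\,g_j^{(1+\nu)N/2}$. That is, $\tau_j=\tau_j^\emptyset$, which is positive.

\emph{It is closed.} A limit of positive eigenvalues is an eigenvalue. By Hurwitz's theorem its $\tau_j$ have no zeros inside $\Sigma$, so they are positive on $\R$. Then \eqref{Tsys} gives $|\tau_j(x\pm\ih)|^2\geq1$ for real $x$, so there are no zeros on the boundary either.

\emph{It is open.} The joint spectrum of a finite commuting family depends continuously on the family. So for nearby $\epsilon$ there is a joint eigenvalue on $\mathcal S$ such that every $\tau_j$ has no zeros on $\Sigma$ and $|\arg\tau_j|<\pi/4$ on $\R$. Indeed, for large $j$ this holds by Lemma~\ref{lemlarge}, uniformly in $\epsilon$. For the remaining finitely many $j$ it holds by uniform closeness on $\Sigma$.

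For this eigenvalue, $Y_j=w_j\tau_{j+1}\tau_{j-1}$ has non-negative real part. Taking logarithms in \eqref{Tsys}, with the branches that are real at $+\infty$, gives $\arg\tau_j=s*\arg(1+Y_j)$. Also
\[
|\arg(1+Y_j)|\leq|\arg\tau_{j+1}|+|\arg\tau_{j-1}|\ .
\]
Applying \eqref{convex} to $D_j=\sup_\R|\arg\tau_j|$ shows that the eigenvalue is positive.
\end{proof}

\subsection{Ground state energies and free energy}
\begin{prop}\label{propexact}
\mbox{}
\begin{enumerate}
\item Let $w_j=\tanh^{2\nu+\delta_{jk}(1+\nu)N}(\pi x/2)$, and let $\ell_k$ be computed from $u[w]$. Then
\begin{equation}\label{Eexact}
E_0=Ne_k+\nu e_k^{\rm s}-\frac\pi{4(1+\nu)}\int_\R\frac{\cosh\pi x}{\sinh^2\pi x}\,\ell_k(x)\,dx\ .
\end{equation}
\item Let $w$ be the simple source with $w_k=\exp\bigl(-\frac{\pi\beta}{2\cosh\pi x}\bigr)$. For $B\geq0$,
\begin{equation}\label{fexact}
f(\beta,B)=e_k-\beta^{-1}u_k[w,\beta B/2](0)\ .
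\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $\epsilon=h=0$. By \eqref{reg}, the logarithmic derivative of $\bt_k(-iy)$ at $y=\h$ equals
\[
2\cH^{\rm ring}-NH_k\quad(\nu=0)\ ,\qquad 4\cH^{\rm open}-2NH_k+4H_k-\tfrac{2k}{k+1}\quad(\nu=1)\ .
\]
In the open case we used that the normalized partial trace of $2\mathsf h-H_k$ is $H_k-\frac k{k+1}$. Since $G'/G(z)=\eta(z+\h)$, the logarithmic derivative of $\gamma_m(-iy)$ at $y=\h$ is $\eta(m+1)-\eta(m)$. Recall that $\eta(m+1)+\eta(m)=1/m$, $\eta(1)=\ln2$ and $\eta(\h)=\pi/2$.

For a joint eigenvalue with energy $E$, put $F(y)=\ln|\tau_k(iy)\tau_k(-iy)|$. By \eqref{Tsys}, $\tau_k^+\tau_k^-=1+O(x^2)$ near $x=0$. So $F(\h)=0$, and the two factors contribute equally to $F'(\h)$. With the constants \eqref{const} we obtain
\begin{equation}\label{Fprime}
F'(\h)=4(1+\nu)\bigl(E-Ne_k-\nu e_k^{\rm s}\bigr)\ .
\end{equation}
By Theorem~\ref{thmpos}, $\ln|\tau_k^+\tau_k^-|\leq\ell_k$ on $\R$. The Poisson formula for the strip then gives
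\[
F(y)\leq\int_\R\frac{\cos\pi y\,\cosh\pi x}{\sinh^2\pi x+\cos^2\pi y}\,\ell_k(x)\,dx\qquad(0\leq y<\h)\ ,
\]
with equality for the positive eigenvalue. Divide by $\cos\pi y$ and let $y\uparrow\h$. This shows that $E$ is at least the right-hand side of \eqref{Eexact}, with equality for the positive eigenvalue.

(2) Consider first the ring with $\epsilon=h=0$. Conjugation by $\sigma^y$ in the auxiliary space shows that $\bt_1(x)^\dagger=\bt_1(\bar x)$. By \eqref{Traw} all eigenvalues $\bt_j$ are then real polynomials. Hence $\tau_k(iy)\tau_k(-iy)=e^{F(y)}$ for real $y$ near $\h$.

We have $|\tau_j(x)|\leq C^N$ for $j\leq k+1$ and $|x|\leq1$, with $C$ independent of $N$. So there is an $r>0$, independent of $N$, such that $|\tau_k^+\tau_k^--1|\leq\h$ for $|x|\leq r$. Thus $\ln|\tau_k|$ is harmonic and $O(N)$ on the discs of radius $r$ around $\pm\ih$, and $F''=O(N)$ near $\h$. For large even $M$ and $\epsilon=\h-\frac\beta{2M}$, equation \eqref{Fprime} gives
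\begin{equation}\label{trotter}
\bigl(\tau_k(i\epsilon)\tau_k(-i\epsilon)\bigr)^{M/2}=\exp\bigl(-\beta(E-Ne_k)+O(N\beta^2/M)\bigr)
\end{equation}
for every eigenvalue.

Let $\tau^{(M)}_k$ be the normalized transfer matrix of the ring with $M$ sites, parameter $\epsilon$ and twist $h=\beta B/2$. Reading an $N\times M$ array of operators $L_k$ by rows and by columns gives
\[
\Tr\Bigl[e^{\beta BS^z}\bigl(\tau_k(i\epsilon)\tau_k(-i\epsilon)\bigr)^{M/2}\Bigr]=\Tr\bigl[\tau_k^{(M)}(0)^N\bigr]\ .
\]
The upper limit in $N$ of the $N$th root of the right-hand side is the spectral radius of $\tau_k^{(M)}(0)$. By Theorem~\ref{thmpos} its logarithm is $u_k[w^{(M)},h](0)$, where $w^{(M)}$ is the source \eqref{source} of the $M$-site ring. By \eqref{trotter}, this logarithm also equals $-\beta(f-e_k)+O(\beta^2/M)$. As $M\to\infty$, $w^{(M)}\to w$ pointwise, and Lemma~\ref{lemcomp}(3) gives \eqref{fexact}.
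\end{proof}

\section{The kink and its linear response}\label{sec4}
In the limits of Theorems~\ref{thmE} and~\ref{thmT}, the function $w_k$ rises from $0$ to $1$ near a point far out on the real axis. This section studies the limiting profile and its response to distant perturbations.

\subsection{The central charge}
Denote the real variable by $\xi$ and put $t=e^{-\pi\xi}$. The \emph{kink} is the simple source $w^\circ$ with $w_k^\circ=e^{-t}$. Let $u^\circ=u[w^\circ]$ and
\[
\cA=\int_\R t\,\ell^\circ_k\,d\xi\ .
\]
For $p>k$, let $w^{(p)}$ be obtained from $w^\circ$ by setting $w_j=0$ for $j\geq p$. Define $u^{(p)}$ and $\cA_p$ accordingly. Put
\[
\lambda_j^{(p)}=\sin\frac{\pi(j+1)}{p+2}\Big/\sin\frac\pi{p+2}\ .
\]

\begin{lem}\label{lemdilog}
We have $\cA_p=\frac\pi6(c_k+c_{p-k}-c_p)$ and $\cA=\frac\pi6c_k$. Moreover,
\begin{equation}\label{pbounds}
\lambda^{(p-k)}_{j-k}\leq e^{u_j^{(p)}}\leq\lambda_j^{(p)}\qquad(k\leq j\leq p)\ .
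\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lemcomp}, $u_j^{(p)}$ is non-decreasing in $\xi$, and its limits at $\pm\infty$ are the solutions for the limiting constant sources. Thus $e^{u_j^{(p)}}$ tends to $\lambda_j^{(p)}$ at $+\infty$. At $-\infty$ it tends to $\lambda_j^{(k)}$ for $j\leq k$, and to $\lambda^{(p-k)}_{j-k}$ for $j\geq k$. This proves \eqref{pbounds}.

For $1\leq j<p$ we have $\ln Y_j=-\delta_{jk}t+s*(\ell_{j+1}+\ell_{j-1})$, with $\ell_0=\ell_p=0$. Insert this in
\[
\sum_{j=1}^{p-1}\int_\R\bigl((\ln Y_j)'\,\ell_j-\ln Y_j\ \ell_j'\bigr)\,d\xi\ .
\]
The convolution terms cancel, because $s$ is even, the $\ell_j$ are bounded and the $\ell_j'$ are integrable. After an integration by parts, the remaining term is $2\pi\cA_p$.

On the other hand, the $j$th integrand is the derivative of $2\mathsf L(Y_j/(1+Y_j))$, where $\mathsf L$ is the Rogers dilogarithm. We use $\mathsf L(z)+\mathsf L(1-z)=\pi^2/6$ and the identity \cite{KR,Ki}
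\[
\sum_{j=1}^{p-1}\mathsf L\bigl((\lambda_j^{(p)})^{-2}\bigr)=\frac{\pi^2}6\,(c_p-1)\ .
\]
At $\pm\infty$ we have $1+Y_j=e^{2u_j}$. Therefore $\pi\cA_p=\frac{\pi^2}6\bigl(1-(c_p-1)+(c_k-1)+(c_{p-k}-1)\bigr)$. Finally, $\cA_p\to\cA$ by Lemma~\ref{lemcomp}(3) and dominated convergence.
\end{proof}

\subsection{The linearized T-system}
For a sequence $b=(b_j)$ of functions with values in $[0,1]$, define
\[
\cD_bd_j=d_j-s*\bigl[b_j(d_{j+1}+d_{j-1})\bigr]\ ,\qquad \mu_j=2s*(1-b_j)\ .
\]
If $d$ does not depend on $\xi$, then
\begin{equation}\label{Dconst}
\cD_bd_j=d_j-\h(1-\mu_j)(d_{j+1}+d_{j-1})\ .
\end{equation}

\begin{lem}\label{lemMP}
Let each $d_j$ be bounded.
\begin{enumerate}
\item Suppose that $\cD_bd_j\leq0$ for $n<j<J$, that $d_n\leq0$ and that $d_J\leq0$. Then $d_j\leq0$ for $n\leq j\leq J$. For $J=\infty$, the last hypothesis is replaced by $\sup d_j\leq o(j)$.
\item Let $n=0$ and $J<\infty$. Suppose that the hypotheses hold only for $|\xi-\xi_0|\leq\rho$, and that $d_j\leq K$ on $\R$ for $j\leq J$, with $K\geq0$. Then $d_j\leq4Ke^{-\rho/2J}$ for $|\xi-\xi_0|\leq\rho/2$.
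\end{enumerate}
\end{lem}

\begin{proof}
In (1), the sequence $\sup(d_j)_+$ is convex. For (2), put
\[
Z_j=2K\cos\frac j{2J}\ \cosh\frac{\xi-\xi_0}J\Big/\cosh\frac\rho J\ .
\]
Since $s*\cosh\omega\xi=\cosh(\omega\xi)/(2\cos\frac\omega2)$ for $|\omega|<\pi$, we have $Z_j=s*(Z_{j+1}+Z_{j-1})$. Hence $\cD_bZ_j\geq0$. Also $Z_j\geq K$ for $|\xi-\xi_0|\geq\rho$. So $\sup(d_j-Z_j)_+$ is convex in $j$ and vanishes at $j=0$ and $j=J$.
\end{proof}

Let $u$ and $\tilde u$ solve \eqref{TBA} with sources $w$ and $\tilde w$, and put $\delta=\tilde u-u$. By the mean value theorem,
\begin{equation}\label{diff}
|\cD_{\bar b}\delta_j|\leq s*\bigl(e^{\tilde u_{j+1}+\tilde u_{j-1}}|\tilde w_j-w_j|\bigr)\ ,\qquad
1-\bar b_j=\int_0^1\frac{d\alpha}{1+Y_j\,e^{\alpha(\delta_{j+1}+\delta_{j-1})}}\ .
\end{equation}
For a simple source $w$, let $b[w]_j=Y_j/(1+Y_j)$, computed from $u[w]$. By \eqref{apriori}, $b=b[w]$ satisfies
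\begin{equation}\label{bsimple}
1-b_j=j^{-2}+O(j^{-3})\ ,\qquad 1-b_j\geq(2j)^{-2}\ ,
\end{equation}
with a constant depending only on $k$. The same bounds hold for $\bar b$ if $u=u[w]$ and $\tilde u=u[\tilde w]$ with both sources simple.

\begin{prop}\label{proplin}
Let $w$ be a simple source and $b=b[w]$.
\begin{enumerate}
\item There is a unique $v=v[w]$ with $\cD_bv=0$, $v_0=0$ and $v_j=j^2+O(j)$. The constant depends only on $k$. For this $b$, Lemma~\ref{lemMP}(1) with $J=\infty$ holds under the weaker hypothesis $\sup d_j\leq o(j^2)$.
\item Let $\Lambda\to\infty$, $J=\lfloor\Lambda^{11/12}\rfloor$ and $\rho\geq\Lambda^{15/16}$. Let $\bar b$ and $d$ depend on $\Lambda$, with $d_0=0$ and $|d_j|\leq\Lambda^C$ on $\R$ for $j\leq J$. Suppose that for $|\xi|\leq\rho$ and $1\leq j<J$,
\begin{gather*}
\bar\mu_j=j^{-2}+O(j^{-3}+\Lambda^{-2})\ ,\qquad \bar\mu_j\geq j^{-2}/C\ ,\\
\cD_{\bar b}d_j=O(j^2\Lambda^{-2})\ ,\qquad d_J=J^2(1+o(1))\ .
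\end{gather*}
Then $d_j=O(j^2)$ for $|\xi|\leq\rho/2$ and $j\leq J$. If in addition $\bar b_j\to b_j$ pointwise for each $j$, then $d_j\to v_j$ pointwise.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{Dconst} and \eqref{bsimple}, $\cD_b(j)\geq1/(4j)$ and $\cD_b(j^2)=O(1/j)$. So for large $K$ we have $\cD_b(j^2+Kj)\geq0\geq\cD_b(j^2-Kj)$, and monotone iteration produces $v$. Subtracting a small multiple of $j^2+Kj$ from $d$ gives the stronger maximum principle, and hence uniqueness.

(2) For $|\xi|\leq\rho$ and $1\leq j<J$, equation \eqref{Dconst} gives
\[
\cD_{\bar b}(j)\geq\frac1{Cj}\ ,\qquad \cD_{\bar b}(j^2)=O\Bigl(\frac1j+\frac{j^2}{\Lambda^2}\Bigr)\ ,\qquad \cD_{\bar b}(j^4)=-5j^2+O\Bigl(j+\frac{j^4}{\Lambda^2}\Bigr)\leq-4j^2+O(1)\ .
\]
Put
\[
Z_j=K(j-\Lambda^{-2}j^4)+\varepsilon j^2\ .
\]
Fix $K$ large. Since $J=o(\Lambda)$, we can choose $\varepsilon=\varepsilon(\Lambda)\to0$ so that $Z_J\geq|d_J-J^2|$. For large $\Lambda$ we then have $\cD_{\bar b}Z_j\geq|\cD_{\bar b}(d_j-j^2)|$.

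Apply Lemma~\ref{lemMP}(2) to $\pm(d_j-j^2)-Z_j$. As $\rho/J\geq\Lambda^{1/48}$, we obtain
\[
|d_j-j^2|\leq Kj+\varepsilon j^2+o(1)\qquad(|\xi|\leq\rho/2)\ .
\]
This is the first claim. For fixed $j$, the function $d_j$ differs by $o(1)$ on compact sets from $s*[\bar b_j(d_{j+1}+d_{j-1})]$, and these convolutions are locally equicontinuous. Any subsequential limit $d'$ solves $\cD_bd'=0$ and satisfies $|d'_j-j^2|\leq Kj$. So it equals $v$.
\end{proof}

\subsection{The response constant}
Write $b^\circ=b[w^\circ]$, $v^\circ=v[w^\circ]$ and
\[
\cA'=\int_\R t\,b_k^\circ\,(v^\circ_{k+1}+v^\circ_{k-1})\,d\xi\ .
\]
For a sequence $\tilde u$, put $\cA(\tilde u)=\int_\R t\,\ln\bigl(1+e^{-t}e^{\tilde u_{k+1}+\tilde u_{k-1}}\bigr)\,d\xi$.

\begin{cor}\label{corresp}
Let $w$ be simple, $\Lambda\to\infty$, $J=\lfloor\Lambda^{11/12}\rfloor$ and $\rho=\Lambda^{23/24}$. Let $\tilde u$ solve \eqref{TBA} with a source $\tilde w$, both depending on $\Lambda$, with $0\leq\tilde u_j\leq\ln j+C$ for $1\leq j\leq J$. Put $\delta=\tilde u-u[w]$. Suppose that for $|\xi|\leq2\rho$ and $1\leq j\leq J$,
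\[
\tilde w_j-w_j=O(e^{-\Lambda})\ ,\qquad \delta_j=O(j^{-1}+j^2\Lambda^{-2})\ ,\qquad \delta_J=\sigma J^2(1+o(1))\ ,
\]
where the number $\sigma$ satisfies $\Lambda^{-4}\leq|\sigma|=o(1)$. Then $\delta_j=O(\sigma j^2)$ for $|\xi|\leq\rho/2$ and $j\leq J$, and $\delta_j/\sigma\to v[w]_j$ pointwise. If $w=w^\circ$, then
\[
\cA(\tilde u)=\cA+\sigma\bigl(\cA'+o(1)\bigr)\ .
\]
\end{cor}

\begin{proof}
Take $\bar b$ from \eqref{diff}. For $|\xi|\leq2\rho$ we have $1-\bar b_j=j^{-2}\bigl(1+O(j^{-1}+j^2\Lambda^{-2})\bigr)$, and $1-\bar b_j\geq j^{-2}/C'$ on all of $\R$. Moreover $\cD_{\bar b}\delta_j=O(j^2e^{-\rho})$ for $|\xi|\leq\rho$. So Proposition~\ref{proplin}(2) applies to $d=\delta/\sigma$. Its first conclusion gives $\delta_j\to0$, hence $\bar b\to b[w]$, and its second conclusion follows.

If $w=w^\circ$, then $\cA(\tilde u)-\cA=\int t\,\bar b_k(\delta_{k+1}+\delta_{k-1})\,d\xi$ with $\bar b_k=O(e^{-t})$. The region $|\xi|>\rho/2$ contributes $O(e^{-\rho})$. On the rest we use dominated convergence.
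\end{proof}

\begin{prop}\label{propconst}
We have $\cA'=6k/\pi$. Moreover, for every simple source $w$, pointwise as $h\to0$,
\begin{equation}\label{twist}
u_j[w,h]=u_j[w]+\tfrac16h^2\,v[w]_j+o(h^2)\ .
\end{equation}
\end{prop}

\begin{proof}
Take $w=w^\circ$, $\tilde u=u^{(p)}$ and $\Lambda=p$. By \eqref{apriori} and \eqref{pbounds},
\[
\delta_j=\ln\frac{\sin(\pi j/p)}{\pi j/p}+O(1/j)\qquad(j\leq J)\ .
\]
Since $J^3\gg\Lambda^2$, Corollary~\ref{corresp} applies with $\sigma=-\pi^2/(6p^2)$. On the other hand, Lemma~\ref{lemdilog} gives
\[
\cA_p-\cA=\frac\pi6(c_{p-k}-c_p)\sim-\frac{\pi k}{p^2}\ .
\]
Hence $\cA'=6k/\pi$.

For \eqref{twist}, take $\tilde u=u[w,h]$ and $\Lambda=1/h$. By \eqref{apriori}, $\delta_j=\ln\frac{\sinh jh}{jh}+O(1/j)$ for $j\leq J$. So the corollary applies with $\sigma=h^2/6$.
\end{proof}

\section{Logarithmic corrections}\label{sec5}
We now apply the results of Section~\ref{sec4} to the three sources of Proposition~\ref{propexact}. In each case it remains to find the amplitude $\sigma$.

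\subsection{Reduction to the kink}
Denote by $\tilde w$ the source for the ring, for the open chain, or for the free energy. Define $a$ respectively by
\[
e^{\pi a}=2N\ ,\qquad e^{\pi a}=4N+4\ ,\qquad e^{\pi a}=\pi\beta\ .
\]
Put $\xi=x-a$ and $t=e^{-\pi\xi}$. In all three cases $\tilde w$ and $\tilde u=u[\tilde w]$ are even in $x$, and
\begin{equation}\label{close}
|\tilde w_k-e^{-t}|\leq Ce^{-2\pi a}\,t^3e^{-t/2}\qquad(x\geq0)\ .
\end{equation}
This follows from $\ln\tanh\frac{\pi x}2=-2\operatorname{artanh}e^{-\pi x}$ in the first two cases, and from $\frac{\pi\beta}{2\cosh\pi x}=t/(1+e^{-2\pi x})$ in the third.

Define $c_{\rm eff}$ in the three cases by
\[
E_0^{\rm ring}=Ne_k-\frac{\pi^2c_{\rm eff}}{12N}\ ,\qquad E_0^{\rm open}=Ne_k+e_k^{\rm s}-\frac{\pi^2c_{\rm eff}}{48(N+1)}\ ,\qquad f(\beta,0)=e_k-\frac{c_{\rm eff}}{3\beta^2}\ .
\]
In \eqref{Eexact} and in $u_k(0)=\int s\,\ell_k$, the weights are $2e^{-\pi x}$ and $e^{-\pi x}$ for $x\geq1$, up to a factor $1+O(e^{-2\pi x})$. The interval $[0,1]$ contributes a doubly exponentially small amount in $a$. Since $\ell_k=O(\tilde w_k)$, Proposition~\ref{propexact} and \eqref{close} give
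\[
c_{\rm eff}=\frac6\pi\,\cA(\tilde u)+O(e^{-2\pi a})\ .
\]

From now on $\Lambda=a$, the numbers $J$ and $\rho$ are as in Corollary~\ref{corresp}, and $\delta=\tilde u-u^\circ$. For large $a$, the hypothesis of that corollary on the sources holds by \eqref{close} and \eqref{source}. Once its two hypotheses on $\delta$ are checked, Lemma~\ref{lemdilog} and Proposition~\ref{propconst} give
\begin{equation}\label{master}
c_{\rm eff}=c_k+\frac{36k}{\pi^2}\,\sigma\,(1+o(1))\ .
\end{equation}

\subsection{The open chain}
By the proof of Theorem~\ref{thmpos} at $\epsilon=\h$, the solution for the source $w_j=\tanh^2\frac{\pi x}2$, $j\geq1$, is $\ln\tau_j^\emptyset$. If we replace its $k$th component by zero, the solution becomes $\ln\tau^\emptyset_{j-k}$ for $j\geq k$. The source $\tilde w$ lies between these two, so
\[
\tau^\emptyset_{j-k}\leq e^{\tilde u_j}\leq\tau_j^\emptyset\qquad(j\geq k)\ .
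\]
Together with \eqref{stirling} and \eqref{apriori}, this gives
\[
\delta_j=-\frac12\ln\Bigl(1+\frac{j^2}{4x^2}\Bigr)+O(1/j)\qquad(x\geq a/2,\ 1\leq j\leq a)\ .
\]
So \eqref{master} holds with $\sigma=-1/(8a^2)$. Since $\pi a\sim\ln N$, this proves \eqref{Eopen}.

\subsection{The ring and the free energy}
In these two cases $\tilde w$ is simple, and the perturbation comes from the second kink at $x=-a$. Put $X=x+a$ and
\[
\Theta_j(X)=\arg\bigl(X+\tfrac{ij}2\bigr)\in(0,\pi)\ ,\qquad \Psi_j=\frac{\Theta_j-\sin\Theta_j\cos\Theta_j}\pi\ .
\]
The function $\Psi_j$ decreases from $1$ to $0$. It satisfies $|\Psi_j'|\leq C/j$ and $\Psi_j(X)=\mathbf 1_{X<0}+O(j^3/|X|^3)$.

Let $F=j^m\varphi(\Theta_j)$ with $\varphi$ smooth on $[0,\pi]$, and regard it as a function of $X$ and $y=j/2$. Its derivatives of order $n$ are $O(j^{m-n})$. We have $\int x^2\,2s(x)\,dx=\frac14$. So for every $b$ satisfying \eqref{bsimple}, Taylor's formula gives
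\[
\cD_bF=\Bigl(-\frac18(\partial_X^2+\partial_y^2)+\frac1{4y^2}\Bigr)F+O(j^{m-3})\qquad(j\geq2)\ .
\]
Now $\Theta$ is harmonic and $\pi\Psi=\Theta-y\,\partial_y\Theta$. It follows that
\begin{equation}\label{taylor}
\begin{aligned}
\cD_b(\Psi_j/j)&=O(j^{-4})\ ,&\qquad \cD_b(j\Theta_j)&=\pi\Psi_j/j+O(j^{-2})\ ,\\
\cD_b(j^{-1})&=O(j^{-4})\ ,&\qquad \cD_b(j^{-2})&=-2j^{-4}+O(j^{-5})\ .
\end{aligned}
\end{equation}

\begin{lem}\label{lemprofile}
Uniformly in $x\in\R$, $j\geq1$ and large $a$,
\[
\delta_j=\frac kj\,\Psi_j(X)+O(j^{-4/3})\ .
\]
\end{lem}

\begin{proof}
By \eqref{apriori}, $\delta_j=O(1/j)$. So we may assume that $j$ is large. Let $n$ be a large integer.

\emph{Step 1: locality.} Suppose that two simple sources differ by $O(e^{-n^2})$ on $[x_0-n^2,x_0+n^2]$. We claim that their solutions at level $n$ differ by $O(n^{-2})$ at $x_0$.

Let $\delta'$ be the difference of the solutions, and let $n_1=\lceil n^{3/2}\rceil$. We have $\delta'_{n_1}=O(1/n_1)$. By \eqref{diff}, $\cD_{\bar b}\delta'_j$ vanishes for $j\neq k$, and for $j=k$ it is $O(e^{-n^2})$ on the middle half of the interval. Also $\cD_{\bar b}(j)\geq1/(4j)$. So Lemma~\ref{lemMP}(2), with height $n_1$ and half-width $n^2/2$, applies to $\pm\delta'_j-Kj/n_1^2$ for a large constant $K$. It gives
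\[
|\delta'_n(x_0)|\leq Kn/n_1^2+O(e^{-\sqrt n/8})=O(n^{-2})\ .
\]

\emph{Step 2: values at level $n$.} By \eqref{close} and evenness, $\tilde w_k-w_k^\circ=O(e^{-\pi X})$ for $X\geq0$. For $X\leq0$, both $1-\tilde w_k$ and $w_k^\circ$ are $O(e^{\pi X})$. The simple sources with $w_k=1$ and $w_k=0$ have $e^{u_n}=n+1$ and $e^{u_n}=n-k+1$. Step 1 therefore gives
\[
\delta_n=\frac kn\,\mathbf 1_{X<0}+O(n^{-2})=\frac kn\,\Psi_n+O(n^{-2})\qquad(|X|\geq2n^2)\ .
\]

\emph{Step 3: propagation to $j>n$.} Put $d_j=\delta_j-k\Psi_j/j$. For $j>n$ we have $\cD_{\bar b}\delta_j=0$, so $\cD_{\bar b}d_j=O(j^{-4})$ by \eqref{taylor}. Consider
\[
Z_j=\frac{K_1}j\bigl(\Psi_j(X-4n^2)-\Psi_j(X+4n^2)\bigr)+\frac{K_2}j\Bigl(\frac2n-\frac1j\Bigr)\ .
\]
The first bracket is non-negative, and it is at least $\h$ for $j=n$ and $|X|\leq2n^2$. So Step 2 gives $Z_n\geq|d_n|$ for large constants $K_1$ and $K_2$. By \eqref{taylor},
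\[
\cD_{\bar b}Z_j\geq\bigl(2K_2(1-C/n)-CK_1\bigr)\,j^{-4}\ .
\]
This exceeds $|\cD_{\bar b}d_j|$ if $K_2$ is large enough compared with $K_1$. Lemma~\ref{lemMP}(1) now yields
\[
|d_j|\leq Z_j\leq\frac Cj\Bigl(\frac{n^2}j+\frac1n\Bigr)\qquad(j\geq n)\ .
\]
Take $n=\lfloor j^{1/3}\rfloor$.
\end{proof}

For $|\xi|\leq2\rho$ we have $X\sim2a$. Hence $\Theta_J\sim J/(4a)$ and $\Psi_J\sim\frac2{3\pi}\Theta_J^3$. Since $J^{10/3}\gg a^3$, Lemma~\ref{lemprofile} gives
\[
\delta_J=\frac{k\,J^2}{96\pi a^3}\,(1+o(1))\ .
\]
So \eqref{master} holds with $\sigma=k/(96\pi a^3)$, that is,
\[
c_{\rm eff}=c_k+\frac{3k^2}{8(\pi a)^3}\,(1+o(1))\ .
\]
This proves \eqref{Ering} and \eqref{free}. Corollary~\ref{corresp} also gives
\begin{equation}\label{deltasmall}
\delta_j=O(j^2a^{-3})\qquad(|\xi|\leq\rho/2,\ j\leq J)\ .
\end{equation}

\subsection{The susceptibility}
Let $\tilde w$ be the source for the free energy, and put $\tilde b=b[\tilde w]$ and $\tilde v=v[\tilde w]$. By \eqref{fexact} and \eqref{twist}, $\chi=\frac\beta{12}\,\tilde v_k|_{x=0}$. We insert $\tilde v_k=s*[\tilde b_k(\tilde v_{k+1}+\tilde v_{k-1})]$ and use evenness in $x$. By \eqref{close} and \eqref{deltasmall}, we may then replace $\tilde b_k$ by $b_k^\circ$. The result is
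\begin{equation}\label{chiint}
\chi=\frac1{6\pi}\int_\R t\,b_k^\circ\,(\tilde v_{k+1}+\tilde v_{k-1})\,d\xi+O(a^{-3})\ .
\end{equation}

Put $d=\tilde v-v^\circ$. Then $d_j=O(j)$ and
\begin{equation}\label{deq}
\cD_{b^\circ}d_j=s*\bigl[(\tilde b_j-b_j^\circ)(\tilde v_{j+1}+\tilde v_{j-1})\bigr]\ .
\end{equation}
For $j>k$ we have $\tilde b_j-b_j^\circ=j^{-2}(\delta_{j+1}+\delta_{j-1})+O(j^{-4})$. So by Lemma~\ref{lemprofile}, the right-hand side of \eqref{deq} equals $2k\Psi_j/j+O(j^{-4/3})$. Comparing with \eqref{taylor}, we find for all $j\geq1$
\[
\cD_{b^\circ}\Bigl(d_j-\frac{2k}\pi\,j\,\Theta_j\Bigr)=O(j^{-4/3})\ ,
\]
where the expression in brackets is taken to be zero at $j=0$. By concavity and \eqref{bsimple}, $\cD_{b^\circ}(j^{2/3})\geq\frac14j^{-4/3}$. The maximum principle of Proposition~\ref{proplin}(1) therefore gives
\[
d_j=\frac{2k}\pi\,j\,\Theta_j+O(j^{2/3})\ .
\]
Since $J^{4/3}\gg a$, it follows that for $|\xi|\leq\rho$,
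\[
d_J=\sigma J^2(1+o(1))\ ,\qquad \sigma=\frac k{2\pi a}\ .
\]

By \eqref{close} and \eqref{deltasmall}, $\tilde b_j-b_j^\circ=O(a^{-3})$ for $|\xi|\leq\rho/2$ and $j<J$. So \eqref{deq} gives $\cD_{b^\circ}(d_j/\sigma)=O(j^2a^{-2})$ for $|\xi|\leq\rho/4$. Proposition~\ref{proplin}(2), with $\bar b=b^\circ$ and $\rho/4$ in place of $\rho$, shows that $d_j/\sigma\to v_j^\circ$ pointwise. For fixed $j$, the quotient $d_j/\sigma$ is bounded for $|\xi|\leq\rho/8$, and it is $O(a)$ elsewhere. By \eqref{chiint} and dominated convergence,
\[
\chi=\frac{\cA'}{6\pi}\Bigl(1+\frac k{2\pi a}+o(a^{-1})\Bigr)\ .
\]
With $\cA'=6k/\pi$ and $\pi a=\ln(\pi\beta)$, this is \eqref{susc}. The proofs of Theorems~\ref{thmE} and~\ref{thmT} are complete.

\section{Further applications and perspectives}\label{sec6}
We close with three questions that the present method does not settle.

\subsection{Higher orders}
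Field theory resums the logarithms in a running coupling, which produces terms with $\ln\ln N$ \cite{Lu}. We expect them to come from the nonlinear terms that Lemma~\ref{lemprofile} treats as errors.

\subsection{Excited states}
The logarithmic splitting of the lowest triplet and singlet is also predicted in \cite{AGSZ}. These states, and the ground states at odd $N$ and odd $k$, are not described by the positive eigenvalue. Our comparison principle only bounds the moduli of their $\tau_j$ from above.

\subsection{Boundary fields}
The TT-relations of \cite{BGL} allow general integrable boundary terms, which change the source in \eqref{Tsys}. Section~\ref{sec4} is insensitive to the source far from the kink. To extend \eqref{Eopen}, one would need an analogue of Theorem~\ref{thmpos} and the new value of $\sigma$.

\appendix
\section{Proof of Proposition~\ref{propTT}}\label{appA}
In this appendix $M_j$ and $\bar M_j$ are built from $\hat L_j$, so the corresponding transfer matrix is $\sT_j(x)/x^\nu$. Let $x=y+\frac{i(j+1)}2$.

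On the auxiliary space $V_1\otimes V_j$, each of $M_1(x)M_j(y)$ and $\bar M_1(x)\bar M_j(y)$ is an ordered product, over the sites, of operators of the form (F2). So both are block triangular, with the same shape. For $\nu=0$ the twist is block diagonal, and taking the trace gives \eqref{TT}.

For $\nu=1$ we follow Sklyanin \cite{Sk}, as do \cite{MN,BGL}. Put $z=i(x+y)$ and $\mathsf R(z)=z-\h+\vec\sigma\cdot\vec S_0$ on $V_1\otimes V_j$. This operator equals $z-1\pm\frac{j+1}2$ on $V_{j\pm1}$. Hence, with $t_1$ the transposition in $V_1$,
\[
\mathsf R(-z)^{t_1}\,\mathsf R(z)^{t_1}=4xy\ ,\qquad \mathsf R(-z)\mathsf R(z)\big|_{V_{j\pm1}}=4(x\mp\ih)(y\pm\ih)\ .
\]
Insert the first identity in the product of the two traces. This gives
\[
4\,\sT_1(x)\sT_j(y)=\tr_{V_1\otimes V_j}\bigl[\mathsf R(-z)\,M_1(x)\bar M_1(x)\,\mathsf R(z)\,M_j(y)\bar M_j(y)\bigr]\ .
\]
The Yang--Baxter equation gives $\bar M_1(x)\mathsf R(z)M_j(y)=M_j(y)\mathsf R(z)\bar M_1(x)$. So the operator under the trace is
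\[
\mathsf R(-z)\cdot M_1(x)M_j(y)\cdot\mathsf R(z)\cdot\bar M_1(x)\bar M_j(y)\ .
\]
All four factors are block triangular with the same shape. Adding the traces of the two diagonal blocks gives \eqref{TT}.

The operators $\bt_1(x)$ commute with each other, by the Yang--Baxter equation for $\nu=0$ and by \cite{Sk} for $\nu=1$. By \eqref{TT}, all the $\sT_j$ commute.

Set $\sT_{-1}=0$ and $C_j=\sT_j^+\sT_j^--\sT_{j+1}\sT_{j-1}$. Write \eqref{TT} for the pairs $(j,y)=(j,x-\ih)$ and $(j-1,x)$, and eliminate $\sT_1(x+\frac{ij}2)$. This gives
\[
\bigl(x+\tfrac{i(j-1)}2\bigr)^\nu\,C_j(x)=\bigl(x+\tfrac{i(j+1)}2\bigr)^\nu\,\langle g_1\rangle\bigl(x+\tfrac{i(j-1)}2\bigr)\,C_{j-1}(x-\ih)\ .
\]
Starting from $C_0=(x^2+\frac14)^\nu$, we get
\[
C_j=\bigl(x^2+\tfrac{(j+1)^2}4\bigr)^\nu\prod_r\langle g_1\rangle(x+ir)\ ,\qquad r=-\tfrac{j-1}2,\dots,\tfrac{j-1}2\ .
\]
Comparing zeros shows that
\begin{equation}\label{phi}
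\prod_rg_1(x+ir)=\phi_j^+\phi_j^-\,g_j\ ,\qquad \phi_{j+1}\phi_{j-1}=x^{\delta_{jk}}\,\phi_j^+\phi_j^-\ .
\end{equation}
Dividing the formula for $C_j$ by $\langle\phi_j^+\phi_j^-\rangle$ gives \eqref{Traw}. \qed

\end{document}
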